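# Saddle-shaped solutions of the Allen–Cahn equation are global minimizers in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the saddle-shaped solution of $(-\Delta)^\sigma u=f(u)$ in $\mathbb R^{2m}$ is a global minimizer for all $m\ge m_0$. Here $m_0$ is an absolute constant, independent of $\sigma\in(0,1]$ and of the bistable nonlinearity $f$. Consequently De Giorgi's one-dimensional symmetry fails in high dimensions for every $\sigma$, including $\sigma\le 1/2$. We also prove that the saddle-shaped solution is stable in dimension 12.

## 1. Introduction

Let $0<\sigma\le1$. Let $f\in C^{2,\beta}([-1,1])$ be odd, with $f(1)=0$ and $f''<0$ on $(0,1)$; for example $f(u)=u-u^3$. We study solutions with values in $[-1,1]$ of
$$(-\Delta)^\sigma u=f(u)\quad\text{in }\mathbb R^n. \tag{1}$$
With $G'=-f$, the energy in a ball $B$ is
$$E(w;B)=\frac{c_{n,\sigma}}4\iint_{(\mathbb R^n)^2\setminus(B^c)^2}\frac{|w(z)-w(\bar z)|^2}{|z-\bar z|^{n+2\sigma}}\,dz\,d\bar z+\int_BG(w).$$
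For $\sigma=1$ the first term is replaced by $\frac12\int_B|\nabla w|^2$. A solution $u$ is a *global minimizer* if $E(u;B)\le E(w;B)$ for every ball $B$ and every $[-1,1]$-valued $w$ equal to $u$ outside $B$.

Let $n=2m$, $z=(z',z'')\in\mathbb R^m\times\mathbb R^m$, $s=|z'|$ and $t=|z''|$. A solution is *saddle-shaped* if it depends only on $(s,t)$, satisfies $u(s,t)=-u(t,s)$, and is positive for $s>t$. Its zero set is the Simons cone, which minimizes area for $2m\ge8$ [2]. It has long been expected that $u$ is a global minimizer in high dimensions [3, 5]. Felipe-Navarro and Sanz-Perela [10] describe this as "a property not yet established in any dimension".

### Previous results

- The saddle-shaped solution exists and is unique, and it is unstable for $2m\le6$. See Cabré–Terra [5] and Cabré [3] for $\sigma=1$, and Cinti [6] and [10] for $\sigma<1$.
- It is stable for $2m\ge14$, by [3] for $\sigma=1$ and by [10] for $\sigma<1$. For $\sigma=1$ and $f=u-u^3$, Liu, Wang and Wei [14] proved stability in dimensions 8, 10 and 12.
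- For $\sigma=1$ there are other non-planar minimizers for $n\ge8$ [13], and non-planar monotone solutions for $n\ge9$ [8]. As reported in [10], Chan, Liu and Wei announced the latter result for $1/2<\sigma<1$.
- For $\sigma<1/2$ the sharp-interface limit of $E$ is the fractional perimeter. Novaga and Paolini [15] recently proved that the Simons cone in $\mathbb R^8$ minimizes it for orders close to one, and del Pino and Wei [9] proved this for all orders. Palatucci [16] found a singular minimizing cone in $\mathbb R^7$ for small orders. These results concern the limit problem and do not give minimality for (1).

### New results

**Theorem 1.** *There is an absolute constant $m_0$ such that, for all $m\ge m_0$, all $\sigma\in(0,1]$ and all $f$ as above, the saddle-shaped solution $u$ is a global minimizer. Moreover, for every ball $B$, it is the only continuous function $\mathbb R^{2m}\to[-1,1]$ that solves (1) in $B$ and equals $u$ outside $B$.*

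**Theorem 2.** *For every $\sigma\in(0,1]$ and $n\ge2m_0+1$, equation (1) has a solution $U$ with $\partial_nU>0$ that is not a function of one Euclidean variable.*

**Theorem 3.** *In $\mathbb R^{12}$ the saddle-shaped solution is stable for all $\sigma$ and $f$ as above:*
$$\int f'(u)\eta^2\le\int\eta\,(-\Delta)^\sigma\eta\qquad\text{for all }\eta\in C_c^\infty(\mathbb R^{12}).$$

To my knowledge, Theorem 1 was not known in any dimension, Theorem 2 is new for $\sigma\le1/2$, and Theorem 3 is new apart from the case treated in [14]. I have not computed $m_0$, and the proof does not reach the conjectured optimal range $2m\ge8$.

### Method

Arenas, Ciaurri and Labarga [1], following [11], prove a fractional Hardy inequality in two steps. They express the operator through a positive semigroup, and they find an explicit power-like ground state. Positivity of the kernel then turns a pointwise relation into an energy inequality.

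Section 4 applies this scheme directly and proves Theorem 3. For Theorem 1 we use a sweeping argument. It rests on the positive functions $u-u\circ\Phi_\lambda$, where $\Phi_\lambda$ displaces the cone by an amount comparable to $\lambda^4|z|^{-3}$. The required inequality is proved for the heat semigroup, on a class of functions that does not depend on $f$ or $\sigma$.

## 2. Tools

From now on $m\ge3$ and $u$ is the saddle-shaped solution. We use the following known facts.

**(F1)** The solution $u$ exists and is unique, $|u|<1$, and $u\to1$ uniformly as $s-t\to\infty$ [3, 5, 6, 10].

**(F2)** Entire solutions of (1) are $C^2$ with bounded first and second derivatives. On $\mathbb R$ there is a unique increasing solution $L$ with $L(0)=0$ and $L(\pm\infty)=\pm1$, and it is odd [4].

**(F3)** A finite-energy weak solution of $(-\Delta)^\sigma d\in L^\infty(B)$ that vanishes outside the ball $B$ is continuous on $\mathbb R^n$ [17].

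**(F4)** (Strong maximum principle.) Let $d\ge0$ be bounded and continuous on $\mathbb R^n$ and positive on $\partial B$. If $(-\Delta)^\sigma d+\Lambda d\ge0$ in $\mathcal D'(B)$ for a constant $\Lambda$, then $d>0$ in $B$.

Let $P_\tau=e^{\tau\Delta}$. For $\Lambda>\max|f'|$ put
$$g(v)=v+f(v)/\Lambda,\qquad \mathcal R=\Lambda\big(\Lambda+(-\Delta)^\sigma\big)^{-1}.$$
Then $g$ is an odd bijection of $[-1,1]$, concave on $[0,1]$, with $g'>0$ and $g'(\pm1)<1$. The function $x\mapsto\Lambda/(\Lambda+x^\sigma)$ is completely monotone. By Bernstein's theorem,
$$\mathcal R=\int_0^\infty P_\tau\,d\pi(\tau) \tag{2}$$
for a probability measure $\pi$ on $(0,\infty)$. Thus $\mathcal R$ is convolution with a strictly positive probability density. Equation (1) is equivalent to $u=\mathcal Rg(u)$.

Write $k=m-1$, $r=|z|$ and $X=\partial_s+\partial_t$. On functions of $(s,t)$,
$$\Delta=\Delta_0+kD,\qquad \Delta_0=\partial_s^2+\partial_t^2,\qquad D=s^{-1}\partial_s+t^{-1}\partial_t.$$

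## 3. An invariant class

Consider bounded functions $w\in C^2(\mathbb R^{2m})$ of $(s,t)$, with $w(s,t)=-w(t,s)$, whose first and second derivatives grow at most polynomially. Write $p=w_s$ and $q=-w_t$. Let $\mathcal K$ be the class of those $w$ that satisfy, on $\Omega=\{s>t>0\}$,
$$q\ge0,\quad Xw\ge0,\quad w_{st}\ge0,\quad tp\le sq,\quad Xq\le q/t,\quad X^2w\le0. \tag{3}$$
In particular $w\ge0$ on $\Omega$. The class is invariant under dilations.

For $u$, the first three inequalities are in [3, 10]. Inequalities like the fourth and fifth were used for $\sigma=1$ in [14].

**Lemma 4.** *If $w\in\mathcal K$, then $P_\tau w\in\mathcal K$. If also $|w|\le1$, then $g(w)\in\mathcal K$. Finally, $u\in\mathcal K$.*

*Proof.* Let $\square=\partial_\tau-\Delta$. We use the following maximum principle. Suppose that $\psi$ is continuous on $\{s\ge t>0\}\times[0,\tau_1]$ and polynomially bounded, and that $(\square+V)\psi\le0$ in $\Omega$ with $V\ge0$. If $\psi\le0$ initially and on $\{s=t\}$, then $\psi\le0$. To prove this, subtract a small multiple of $t^{2-m}+e^{K\tau}(1+r^2)^j$, with $j$ and then $K$ large, and consider a positive maximum.

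Let $W=P_\tau w$. Now write $p=W_s$, $q=-W_t$, $Y=tp-sq$ and $Q=Xq-q/t$. Note that $q/t$ is bounded by the Hessian of $W$. Differentiating $\square W=0$ gives
$$\begin{aligned}
(\square+kt^{-2})\,q&=0,\\
(\square+ks^{-2})\,XW&=k(t^{-2}-s^{-2})\,q,\\
(\square+ks^{-2}+kt^{-2})\,W_{st}&=0,\\
(\square+ks^{-2}+kt^{-2})\,Y&=-4W_{st},\\
(\square+2mt^{-2})\,Q&=-\big((k+2)t^{-2}-ks^{-2}\big)W_{st},\\
(\square+2ks^{-2})\,X^2W&=2k(t^{-2}-s^{-2})\,Q+2ks^{-3}t^{-1}Y .
\end{aligned}$$
By oddness, $W$, $XW$, $W_{st}$, $Y$ and $X^2W$ vanish on $\{s=t\}$.

First, $W\ge0$ in $\Omega$, so $q\ge0$ on $\{s=t\}$. The first four equations then give, in turn, $q\ge0$, $XW\ge0$, $W_{st}\ge0$ and $Y\le0$. On $\{s=t\}$ we now have $0\le\partial_tY=-tQ$. The last two equations therefore give $Q\le0$ and $X^2W\le0$.

The assertion about $g(w)$ follows from the chain rule, since $g'(w)>0\ge g''(w)$ on $\Omega$. As $s^2-t^2$ satisfies (3), the same computation shows that $\tanh(j(s^2-t^2))\in\mathcal K$ for $j>0$.

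Let $\mathcal K'$ be the set of measurable $w$ with $|w|\le1$ and $P_\tau w\in\mathcal K$ for all $\tau>0$. It is closed under a.e. limits, so it contains $u_0=\operatorname{sgn}(s-t)$. It is closed under $\mathcal R$ by (2). It is closed under $g$ because $g(w)=\lim_{\tau\to0}g(P_\tau w)$ a.e. Hence the iterates $u_{j+1}=\mathcal Rg(u_j)$ lie in $\mathcal K'$.

By the maximum principle, $P_\tau$ preserves the order on $\Omega$ among odd functions of $(s,t)$. Thus $u_0\ge u_1\ge\dots\ge u$ on $\Omega$. The limit is a saddle-shaped solution, so it equals $u$ by (F1). Therefore $u\in\mathcal K'$, and $u\in\mathcal K$ by (F2). ∎

## 4. The ground state representation: proof of Theorem 3

Let $k=5$ and
$$B_1=\frac2{t^2},\qquad B_2=\frac8{(s+t)^2}+\frac1{s^2}-\frac1{t^2}.$$
For $w\in\mathcal K$ define $\mathcal Tw=B_1p+B_2q$ on $\Omega$, and extend it evenly under $s\leftrightarrow t$. Then $\mathcal Tw=B_1Xw+(B_1+B_2)q\ge0$. The extension is $C^1$ across the cone, because $B_1=B_2$ there and $B_1+B_2$ and $p+q$ are symmetric.

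For smooth $w\in\mathcal K$, on $\Omega$,
$$\Delta\mathcal Tw-\mathcal T\Delta w=\Big(\Delta B_1+\frac{5B_1}{s^2}\Big)p+\Big(\Delta B_2+\frac{5B_2}{t^2}\Big)q-4(t^{-3}-s^{-3})w_{st}+2(\partial_tB_2)Xq.$$
Since $\partial_tB_2\ge0$, the inequalities (3) bound the right side by $\mathsf ap+\mathsf bq$, where $\mathsf a$ and $\mathsf b$ are homogeneous of degree $-4$. Normalize $s+t=2$ and put $x=1/t=1+d$ and $y=1/s=(1+d)/(1+2d)$, with $d\ge0$. Then
$$\mathsf a=10x^2y^2-8x^4\le2,\qquad \mathsf b=3x^4-4y^4+5x^2y^2-20xy+10x^2-4x+6.$$
We have $x^2-y^2=4d(1+d)^3/(1+2d)^2\ge27d/8$ and $0\le xy-1\le d/2$. Therefore
$$\begin{aligned}-(\mathsf a+\mathsf b)&=4(x^2-y^2)^2+(20xy-7x^2y^2)+(x^4-10x^2+4x-6)\\&\ge45d^2+(13-2d^2)-(11+12d+4d^2).\end{aligned}$$
By (3), $0\le p-q\le2dq$. Hence $\mathsf ap+\mathsf bq\le-(2-16d+39d^2)q\le0$.

So $\mathcal TP_\tau w$ is a nonnegative supersolution of the heat equation off the polar set $\{st=0\}$. It follows that $\mathcal TP_\tau w\ge P_\tau\mathcal Tw$.

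Take $w=g(u)$ and integrate using (2). The function $\psi=g'(u)\mathcal Tu$ satisfies $\psi/g'(u)\ge\mathcal R\psi>0$. It serves as the ground state in the identity
$$\int\frac{\mathcal R\psi}\psi\eta^2-\int\eta\,\mathcal R\eta=\frac12\iint\mathcal R(z-\bar z)\psi(z)\psi(\bar z)\Big(\frac{\eta(z)}{\psi(z)}-\frac{\eta(\bar z)}{\psi(\bar z)}\Big)^2dz\,d\bar z\ \ge0 .$$
Consequently
$$\int\eta\,(-\Delta)^\sigma\eta\ \ge\ \Lambda\int\eta\,(1-\mathcal R)\eta\ \ge\ \int\frac{f'(u)}{1+f'(u)/\Lambda}\,\eta^2 .$$
Let $\Lambda\to\infty$. ∎

## 5. A finite deformation

Let $F=\{s^4-t^4>1\}$ and $\Gamma=\partial F$. This set appears in De Philippis and Paolini's proof that the Simons cone minimizes area [7].

**Proposition 5.** *There are a constant $m_0$ and a map $\Phi$ of the quadrant $\{s,t\ge0\}$ into itself with the following properties. Put $\Phi_\lambda(s,t)=\lambda\Phi(s/\lambda,t/\lambda)$ for $\lambda>0$. If $m\ge m_0$ and $w\in\mathcal K$, then:*

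*(a) $w\circ\Phi_\lambda$ is jointly continuous in $(\lambda,z)$, is nonpositive outside $\lambda F$, and satisfies $w\circ\Phi_\lambda\le w$.*

*(b) $(P_\tau w)\circ\Phi_\lambda\le P_\tau(w\circ\Phi_\lambda)$ for all $\tau>0$.*

*(c) As $\lambda\to0$, $\Phi_\lambda(s,t)\to(s,t)$ whenever $s,t>0$ and $s\ne t$. As $\lambda\to\infty$, the second component of $\Phi_\lambda$ minus the first tends to $+\infty$ uniformly on bounded sets.*

In the proof, $c$ and $K$ denote positive constants. They may depend on objects already fixed, but never on $m$, on $w$, or on the point. By scaling it suffices to prove the inequalities for $\lambda=1$.

### Step 1. The distance to $\Gamma$

In the $(s,t)$-plane, $\Gamma$ is the graph of the smooth, even, convex function $\varphi(t)=(1+t^4)^{1/4}$. Let $a$ be $\sqrt2$ times the signed distance to $\Gamma$, positive in $F$, and put
$$h=s-t-a,\qquad e=st\,Da+a.$$
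Where $a$ is smooth, write $\nabla a=(\nu_1,-\nu_2)$. Then $\nu_1^2+\nu_2^2=2$ and $0\le\nu_2\le1\le\nu_1$. We claim the following in the open quadrant.

1. We have $h\ge0$ everywhere and $h\le1$ on $\bar F$.
2. There is $r_1$ such that, for $r\ge r_1$, the function $a$ is smooth and
$$cr^{-3}\le h,\,e\le Kr^{-3},\qquad|\nu_i-1|\le Kr^{-4},\qquad|\Delta_0a|\le Kr^{-5}. \tag{4}$$
3. For each $\rho$ there is $\varepsilon\in(0,1)$ such that $a$ is smooth with bounded derivatives on $\{r\le\rho,\ a\le\varepsilon\}$, and
$$Da\ge\varepsilon\quad\text{on that set}. \tag{5}$$

To prove these, let $(s_0,t_0)\in\Gamma$ be a nearest point; necessarily $t_0>0$. Then $(s,t)=(s_0,t_0)+\frac a2(\nu_1,-\nu_2)$, where $(\nu_1,\nu_2)=\sqrt2\,(s_0^3,t_0^3)/\sqrt{s_0^6+t_0^6}$. This gives
$$h=s_0-t_0-a\Big(1-\frac{\nu_1+\nu_2}2\Big),\qquad e=s_0t_0\delta_0+a(1-\nu_1\nu_2),$$
where
$$\delta_0=\frac{\nu_1}{s_0}-\frac{\nu_2}{t_0}=\frac{\sqrt2}{(s_0^2+t_0^2)\sqrt{s_0^6+t_0^6}}.$$
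Claim 1 follows from the formula for $h$ and from $F\subset\{s>t\}$.

The distance to $\Gamma$ is at most $r/\sqrt2+1$. So $cr\le t_0\le Kr$ when $r$ is large. On that interval $\varphi''=O(r^{-5})$, and the squared distance from $(s,t)$ to $(\varphi(t_0),t_0)$ is uniformly convex in $t_0$. Hence $a$ is smooth, and the curvature formula for the Laplacian of a distance function gives $\Delta_0a=O(r^{-5})$. Moreover $s_0-t_0\asymp r^{-3}$ and $\nu_1-\nu_2=O(r^{-4})$. Both $1-\nu_1\nu_2$ and $2-\nu_1-\nu_2$ are therefore $O(r^{-8})$. This proves (4).

By convexity, $a$ is smooth outside $F$ and near $\Gamma$, and it is even in $t$. Outside $F$ we have $s\le s_0$ and $t\ge t_0$, so $Da\ge\delta_0$. Claim 3 follows by continuity of $Da$ near $\Gamma$.

### Step 2. A criterion

Let $M>N>0$ be smooth functions of $(s,t)$, and suppose that $\alpha=M-N$ satisfies $|\nabla\alpha|^2=2$. Define
$$b=\nabla M\cdot\nabla\alpha-1,\qquad I_0=2b+N\Delta\alpha+\frac{k\alpha}M,\qquad I_1=2b+N\Delta\alpha+\alpha\Delta M .$$
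For $w\in\mathcal K$ put $\mathcal E=\Delta[w(M,N)]-(\Delta w)(M,N)$. The chain rule gives
$$\mathcal E=(|\nabla M|^2-1)X^2w+2b\,Xq+\Big(\Delta M-\frac kM\Big)Xw+\Big(\Delta\alpha+\frac{k\alpha}{MN}\Big)q,$$
with the derivatives of $w$ evaluated at $(M,N)$.

By (3), $X^2w\le0$, $Xq\le q/N$, and $Xw=\theta\alpha q/N$ for some $\theta\in[0,1]$. Replacing $X^2w$ by $0$ and $Xq$ by $q/N$ turns the right side into $\frac qN\big((1-\theta)I_0+\theta I_1\big)$. Hence
$$|\nabla M|\le1,\quad b\le0,\quad I_0,I_1\ge0\quad\Longrightarrow\quad\mathcal E\ge0, \tag{6}$$
$$|\nabla M|\ge1,\quad b\ge0,\quad I_0,I_1\le0\quad\Longrightarrow\quad\mathcal E\le0. \tag{7}$$

### Step 3. The map inside $F$

For a large constant $R$ put
$$\xi=r-s=\frac{t^2}{r+s},\qquad A=\frac{R^4}{3(R+\xi)^3},\qquad\mu=\frac{R^4}{(R+\xi)^4},\qquad S=s-A .$$
Then $\nabla S=(1-\mu)\nabla s+\mu\nabla r$, so $|\nabla S|\le1$. Since $|\nabla\xi|^2=2\xi/r$ and $r\le\sqrt2s$ on $F$,
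$$\Delta S=\frac ks+\mu\Big(\frac{2k+1}r-\frac ks-\frac{8\xi}{r(R+\xi)}\Big)\ge\frac ks\qquad\text{for }k\ge14. \tag{8}$$

We can fix $R$ so that, at all points of $\bar F$ with $a\le S+1$,
$$t\ge R/10\ge r_1,\qquad A\ge2h,\qquad-3\mu t/r\le\nabla S\cdot\nabla a-1\le0. \tag{9}$$
Indeed, at such points $A\le t+h+1\le t+2$. Since $\xi\le t$, the inequality $t\le R/10$ would give $A\ge R/4$, which is impossible for large $R$. Thus $R+\xi\le11t$. This yields $A\ge cR^4r^{-3}$ and $\mu t/r\ge cR^4r^{-4}$ with $c$ absolute. The remaining parts of (9) follow from (4) and
$$\nabla S\cdot\nabla a-1=\nu_1-1-\mu(\nu_1\xi+\nu_2t)/r .$$

Take $\varepsilon$ from (5) with $\rho=R$, and note that $r\le R$ on $F\cap\{S\le1\}$. Choose a smooth convex $\chi:\mathbb R\to(0,\infty)$ with $0<\chi'\le1$, $\chi'(0)\le1/2$, and $\chi(x)=x$ for $x\ge\varepsilon$. On $F$ define
$$M=\chi(S),\qquad N=(M-a)_+,\qquad\Phi=(M,N).$$
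Then $M\le s$, $|\nabla M|\le1$ and $\Delta M\ge\chi'(S)k/s$. By (5) and (9), $a$ is smooth near $\{a\le M\}$. We show that $\mathcal E\ge0$ for large $k$.

**The region $a<M$.** Here $\alpha=a$. We have $b\le0$: for $S\le0$ because $|\nabla M|\le1/2$, and for $S\ge0$ by (9). It remains to check that $I_0,I_1\ge0$.

If $S\le\varepsilon$, then $a\le\varepsilon$ and (5) applies. Each of $\Delta a$, $\Delta M$ and $k/M$ is at least $ck-K$. Also $N+a=M\ge c$, and $b$ is bounded. So $I_0,I_1\ge0$ for large $k$.

If $S\ge\varepsilon$, then $M=S$ and $N=t+h-A\le t-A/2$. By (8), both $I_0$ and $I_1$ are at least $2b+N\Delta_0a+kJ$, where
$$J=N\,Da+\frac as=\frac{Ne+a(t-N)}{st}\ \ge\ c\,\frac{Nr^{-3}+aA}{st}.$$
By (4), $N|\Delta_0a|\le KJ$. By (9), $st|b|\le3\mu t^2\le6r\mu\xi\le18rA$.

Now $N+a=S\ge cr$, so either $a\ge cr/2$ or $N\ge cr/2$. In the second case $t\ge cr/2$, and hence $A\le Kr^{-3}$. In both cases $rA\le K(Nr^{-3}+aA)$. Thus $|b|\le KJ$, and $I_0,I_1\ge(k-K)J\ge0$ for large $k$. Now (6) applies.

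**The region $a\ge M$.** Here $w\circ\Phi=w(M,0)$. Letting $t\to0$ in (3) gives $w_{ss}\le-w_{tt}$ and $0\le w_s/M\le-w_{tt}$ at $(M,0)$. Therefore
$$\Delta[w(M,0)]-(\Delta w)(M,0)=(|\nabla M|^2-1)w_{ss}+\Big(\Delta M-\frac kM\Big)w_s-m\,w_{tt}\ \ge\ w_s\Delta M\ge0 .$$

Since $w_t(\cdot,0)=0$, the function $w\circ\Phi$ is locally $C^{1,1}$ in $F$. Hence $\Delta(w\circ\Phi)\ge(\Delta w)\circ\Phi$ in $F$ in the sense of distributions.

### Step 4. The map outside $F$

Let $M_+(t)$ be the value of the preceding function $M$ at $(\varphi(t),t)\in\Gamma$. It is positive, and it is at least $t-K_0t^{-3}$ for large $t$, with some $K_0>0$. Choose a smooth nondecreasing function $\gamma$ such that $0<\gamma\le M_+$, $\gamma$ is constant near $0$, and $\gamma(t)=t-K_0t^{-3}$ for large $t$.

Outside $F$ put $\alpha=-a$ and $\omega=(1+s^2)^{-2}$. For a large constant $C$ define
$$M=\gamma(t)+C\alpha\omega,\qquad N=M-\alpha,\qquad\Phi=(N,M).$$
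Thus $w\circ\Phi=-w(M,N)$, and we must verify (7). We have
$$M_s\le-C\omega,\qquad M_t\ge\gamma',\qquad b=\gamma'\nu_2-1+2C\omega+C\alpha\nu_1|\omega'| . \tag{10}$$
For large $k$ we have $\Delta\omega\le0$, and $\Delta\alpha\le0$ by (4) and (5). So $\Delta M\le\gamma''+k\gamma'/t+3C|\omega'|$. Once we know $N>0$, it follows that $I_0,I_1\le H-kJ$, where now
$$J=N\,Da-\alpha\max\Big(\frac{\gamma'}t,\frac1\gamma\Big),\qquad H=2b+N|\Delta_0a|+\alpha\big(|\gamma''|+3C|\omega'|\big).$$
We fix a large $t_1$, then $C$, and finally take $k$ large. The constants $c$ and $K$ do not depend on $C$ until $C$ is fixed.

**The region $t\ge t_1$.** Here $s\le t+1$, $r\asymp t$ and $\omega\ge ct^{-4}$. Since $\gamma'\ge1$, (10) and (4) give $|\nabla M|\ge1$ and, for large $C$, $b\ge0$. Also
$$N\ge s+C\alpha\omega-Kt^{-3},\qquad st\,Da=\alpha+e,\qquad\max\Big(\frac{\gamma'}t,\frac1\gamma\Big)\le\frac1t+\frac K{t^5}.$$
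Using $s\ge t-\alpha$, and taking $t_1$ large, we obtain
$$st\,J\ \ge\ ct^{-2}+C\alpha^2\omega-K\alpha t^{-3}\ \ge\ \tfrac12\big(ct^{-2}+C\alpha^2\omega\big). \tag{11}$$
The last step is the arithmetic–geometric mean inequality, valid for large $C$. In particular $J>0$, so $N>0$. Either $s\ge t/2$ or $\alpha\ge t/2$, and in both cases (11) gives $st\,J\ge ct^2\omega$.

With $C$ fixed, we have $N,\alpha\le Kt$, $|\omega'|\le4\omega/s$ and $b\le K\omega t/s$. These give $st\,H\le Kt^2\omega$. So $I_0,I_1\le0$ for large $k$.

**The region $t\le t_1$.** This region is bounded, and on it $Da\ge c$, $\omega\ge c$ and $\max(\gamma'/t,1/\gamma)\le K$. For large $C$, (10) gives $|\nabla M|\ge1$ and $b\ge0$. Moreover $N=\gamma+(C\omega-1)\alpha>0$ and $J\ge c\gamma(0)$. Since $H$ is bounded, $I_0,I_1\le0$ for large $k$.

The map $\Phi$ is now fixed and does not depend on $m$. Choose $m_0$ so that all the requirements on $k$ hold for $m\ge m_0$.

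### Step 5. Conclusion

**Proof of (b).** The function $w\circ\Phi$ vanishes on $\Gamma$ from both sides, so it is continuous and locally Lipschitz. Its derivative along the normal pointing into $F$ equals $\sqrt2\,q(M_+,M_+)$ from inside and $\sqrt2\,q(\gamma,\gamma)$ from outside.

On the diagonal, $Xq=-\partial_t(Xw)\ge0$, because $Xw$ is nonnegative in $\Omega$ and vanishes on the diagonal. Since $M_+\ge\gamma$, the jump contributes a nonnegative measure to the Laplacian. The axes $\{st=0\}$ have codimension $m$ and are removable for locally Lipschitz functions. Thus
$$\Delta(w\circ\Phi)\ge(\Delta w)\circ\Phi\quad\text{in }\mathcal D'(\mathbb R^{2m}).$$
By Lemma 4 this applies to $P_\tau w$. So $(P_\tau w)\circ\Phi$ is a bounded continuous subsolution of the heat equation with initial value $w\circ\Phi$. This proves (b).

**Proof of (a).** Only $w\circ\Phi\le w$ remains. By (3), $w$ has two monotonicity properties on $\bar\Omega$:

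- It is nondecreasing in the coordinates $(s,\,s-t)$.
- It is nondecreasing in the coordinates $(s^2-t^2,\,s-t)$.

In both cases, two ordered points can be joined within $\bar\Omega$ by increasing the first coordinate and then the second.

In $F$ we have $M\le s$ and $M-N\le a\le s-t$, so the first property applies. Outside $F$ with $s\ge t$ we have $w\circ\Phi\le0\le w$.

For $s<t$ we need $w(M,N)\ge w(t,s)$, and we know that $M-N=t-s+h\ge t-s$. If $t\le t_1$, then $\alpha\ge c$, so $M\ge t$ for large $C$. If $t\ge t_1$, then as in (11),
$$M^2-N^2-(t^2-s^2)\ge h(s+t)+2C\alpha^2\omega-K\alpha t^{-3}\ge0$$
for large $C$. We include these two requirements in the choice of $C$.

**Proof of (c).** Along every ray other than the axes and the diagonal, $\Phi(s,t)-(s,t)$ is bounded. This gives the first limit. The second holds because $\alpha\ge1$ near the origin. ∎

## 6. Proof of Theorem 1

Let $v_\lambda=u\circ\Phi_\lambda$. By Lemma 4, $g(u)\in\mathcal K$. So Proposition 5(b) and (2) give
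$$v_\lambda=(\mathcal Rg(u))\circ\Phi_\lambda\le\mathcal Rg(v_\lambda). \tag{12}$$
Equivalently, $(-\Delta)^\sigma\mathcal Rv_\lambda\le\mathcal Rf(v_\lambda)$. Letting $\Lambda\to\infty$ shows that
$$(-\Delta)^\sigma v_\lambda\le f(v_\lambda)\quad\text{in }\mathcal D'(\mathbb R^{2m}).$$

By (a), $v_\lambda\le u$, with strict inequality on $\{s>t\}\setminus\lambda F$. Hence
$$u-v_\lambda\ge\mathcal R\big(g(u)-g(v_\lambda)\big)>0\quad\text{everywhere}.$$
By (c) and (F1), $v_\lambda\to-1$ locally uniformly as $\lambda\to\infty$, and $v_\lambda\to u$ on a dense set as $\lambda\to0$.

Let $w:\mathbb R^{2m}\to[-1,1]$ be continuous, solve (1) in $B$, and equal $u$ outside $B$. By (F4) applied to $w+1$, we have $w>-1$ on $\bar B$. So the set
$$\{\lambda>0:\ w>v_\lambda\text{ on }\bar B\}$$
is nonempty, and it is open.

It is also closed in $(0,\infty)$. At a limit point, $d=w-v_\lambda$ is nonnegative, is positive outside $B$, and satisfies $(-\Delta)^\sigma d+\Lambda d\ge0$ in $B$. So (F4) applies.

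Therefore $w>v_\lambda$ for all $\lambda$, and $w\ge u$. The same argument applied to $-w(z'',z')$ gives $w\le u$. This proves the uniqueness statement.

Finally, the direct method gives a minimizer $w$ of $E(\cdot\,;B)$ among $[-1,1]$-valued functions equal to $u$ outside $B$. Extend $G$ by a constant outside $[-1,1]$; the extension is $C^1$. By truncation, $w$ is also an unconstrained minimizer, so it solves (1) in $B$. It is continuous by (F3) applied to $w-u$. Hence $w=u$. ∎

## 7. Proof of Theorem 2

We follow the idea of Jerison and Monneau [12], who derived a monotone solution from a symmetric minimizer when $\sigma=1$. It suffices to treat $n=2m+1$ with $m=m_0$, since further variables can be added trivially. Write points as $(z,\zeta)\in\mathbb R^{2m}\times\mathbb R$, and let $B\subset\mathbb R^{2m}$ be a ball centred at $0$.

**Rigidity in $B$.** Suppose $W:\mathbb R^{2m}\to[-1,1]$ satisfies $W=\mathcal Rg(W)$ on $\bar B$ and equals one of $u$, $1$, $-1$ outside $\bar B$. Then it equals that function everywhere.

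For $u$, repeat the argument of Section 6. A touching point in $\bar B$ is excluded by (12) and the positivity of the kernel. For $\pm1$, use the translates of $L(z_1)$ in place of $v_\lambda$.

**A problem in a cylinder.** Let $Z=\bar B\times\mathbb R$. For $\vartheta\in[0,1]$ consider
$$U=\mathcal Rg(U)\ \text{ on }Z,\qquad U=L\big(\vartheta\zeta+(1-\vartheta)L^{-1}(u(z))\big)\ \text{ outside }Z. \tag{13}$$
Monotone iteration, starting from $-1$ and from $1$ on $Z$, gives a minimal solution $\underline U$ and a maximal solution $\overline U$. Both are nondecreasing in $\zeta$. All solutions have a modulus of continuity on $Z$ that depends only on $\mathcal R$. We claim that $\underline U=\overline U$.

If $\vartheta=0$, both are independent of $\zeta$, so both equal $u$ by rigidity.

Let $\vartheta>0$. By rigidity and Dini's theorem, both solutions tend to $\pm1$ uniformly on $\bar B$ as $\zeta\to\pm\infty$. Choose neighbourhoods of $1$ and $-1$ on which $g'\le\kappa<1$. Choose $T$ so that, on $Z$, both solutions take values in the corresponding neighbourhood when $\pm\zeta\ge T$. For $\tau>0$ put
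$$d_\tau(z,\zeta)=\overline U(z,\zeta)-\underline U(z,\zeta+\tau).$$
This function is negative outside $Z$.

Suppose that $d_\tau\le0$ on $\bar B\times[-T,T]$. Wherever $d_\tau>0$, the two values lie in the same neighbourhood. So (13) gives $\sup(d_\tau)_+\le\kappa\sup(d_\tau)_+$, and $d_\tau\le0$ everywhere. Positivity of the kernel then gives $d_\tau<0$ on $Z$.

The supposition holds for large $\tau$. By what we just proved and compactness, it is both an open and a closed condition on $\tau>0$. So it holds for all $\tau>0$, and letting $\tau\to0$ proves the claim.

**Passage to the limit.** Let $U_\vartheta$ be the unique solution of (13). By uniqueness and equicontinuity, it depends continuously on $\vartheta$. It is a function of $(s,t,\zeta)$, and it is odd under $(s,t,\zeta)\mapsto(t,s,-\zeta)$. In particular $U_\vartheta(0,0)=0$. Since $U_0=u$ and $U_1=L(\zeta)$, some $\vartheta$ gives $U_\vartheta(0,1)=L(1)/2$.

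Let the radius of $B$ tend to infinity and pass to a locally uniform limit of these solutions. We obtain an entire solution $U(s,t,\zeta)$ that is nondecreasing in $\zeta$, with $U(0,0)=0$ and $U(0,1)=L(1)/2$. Then
$$\partial_\zeta U=\mathcal R\big(g'(U)\,\partial_\zeta U\big)>0.$$

By symmetry, $\nabla U(0,0)$ points in the $\zeta$ direction. If $U$ were a function of one Euclidean variable, it would therefore depend only on $\zeta$. Its limits at $\pm\infty$ would be zeros of $f$, hence $\pm1$, and (F2) would give $U=L$. This contradicts $U(0,1)=L(1)/2$. ∎
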